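\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\k}{\mathbf{k}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\ov}{\overline}
\newcommand{\ot}{\otimes}
\newcommand{\sub}{\subset}
\newcommand{\srk}{\operatorname{srk}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Rational linear subspaces in hypersurfaces over cyclotomic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\sub\P^{n-1}$ be a hypersurface of degree $d$, with arbitrary singularities, defined over a number field.
We show that $X$ has a point over a cyclotomic extension as soon as $\log_2 n\ge d^{3+2\log_2 d}$.
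The previously known bounds required $\log n$ to be exponential in $d$, even for points over solvable extensions.
We prove similar bounds for systems of forms and for linear subspaces.
For totally imaginary number fields, we show that a bound of this type holds if and only if one holds for $p$-adic fields.
The proofs rest on a reduction, valid over every field of characteristic zero, that halves the degree at polynomial cost.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a form of degree $d\ge2$ in $n$ variables over a field $\k$. Its {\it slice rank} $\srk_\k(f)$ is the least
codimension of a $\k$-linear subspace on which $f$ vanishes. Kazhdan and Polishchuk \cite{KP} proved that
$\srk_\k(f)\le d\cdot\srk_{\ov\k}(f)$ when $\k$ is perfect. Thus a very large linear subspace over $\ov\k$ forces one over $\k$.

This inequality carries no information once $\srk_{\ov\k}(f)\ge n/d$, and that is the typical situation: for a general form of degree $d\ge 3$,
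the difference $n-\srk_{\ov\k}(f)$ has order $n^{1/(d-1)}$. In this range even the inequality $\srk_\k(f)<n$, which says that the hypersurface
has a rational point, is a classical problem.

Let $N_\k(d,r)$ denote the least $n$ such that any $r$ forms of positive degrees $\le d$ in $n$ variables over $\k$ have a nontrivial common zero.
By the work of Brauer \cite{Brauer} and Peck \cite{Peck}, it is finite for $p$-adic fields and totally imaginary number fields.
Leep and Schmidt \cite{LS} and then Wooley \cite{W98} made Brauer's induction efficient. Their method lowers the degree by one at the price
of squaring the number of equations, so the resulting bounds are doubly exponential in $d$. For example,
$N_{\Q_p}(d,r)\le (rd^2)^{2^{d-1}}+1$. The same growth appears when solutions in radicals are allowed (see \cite{W99}).

On the other hand, a conjecture attributed to Artin says that the maximal cyclotomic extension $\Q^{ab}$ of $\Q$ is a $C_1$ field, that is,
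$N_{\Q^{ab}}(d,1)=d+1$. Our first result breaks the doubly exponential barrier for this field. Set
$$E(d):=d^{\,3+2\log_2 d}.$$

\medskip

\noindent
{\bf Theorem A}. {\it Let $\k$ be an algebraic extension of $\Q$ containing all roots of unity. Then
$$N_\k(d,r)\le (2r)^{E(d)}.$$
Furthermore, every form $f$ of degree $d\ge2$ in $n$ variables over $\k$ satisfies
$$\srk_\k(f)\le n-\bigl\lfloor \tfrac12\, n^{1/(dE(d))}\bigr\rfloor.$$}

\medskip

In particular, any $r$ forms of degree $\le d$ in $(2r)^{E(d)}$ variables over a number field have a nontrivial common zero over a cyclotomic extension,
and hence one that is expressible in radicals. The exponent of $n$ in the second inequality cannot be larger than $1/(d-1)$, while Brauer's method gives an
exponent that is exponentially small in $d$.

The point of Theorem A is that nothing is assumed about singularities. For nonsingular forms, the circle method of Birch \cite{Birch} and Skinner \cite{Skinner}
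needs only about $d2^d$ variables. Over a global field, however, one cannot pass from nonsingular forms to singular ones by taking limits.
Lampert, Snowden and Ziegler \cite{LSZ} treat arbitrary systems, including forms of odd degree over $\Q$, with bounds that are polynomial in $r$
but whose exponents are not made explicit in $d$. Theorem A concerns large degrees. In small degrees much better bounds are known;
see for instance the recent bound $30r^2$ of Dietmann and Wooley \cite{DW} for systems of cubics.

Our second goal is to understand what is needed for a bound of the same shape over a fixed number field, such as $\Q(i)$.
It turns out that the problem is entirely local.

\medskip

\noindent
{\bf Theorem B}. {\it Let $\k$ be a totally imaginary number field, and let $d\ge1$ and $a\ge 1$ be integers.
Suppose that $N_{\k_v}(d,s)\le(2s)^a$ for all finite places $v$ and all $s\ge1$. Then for all $r\ge1$,
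$$N_\k(d,r)\le (2r)^{a^{\log_2 d}E(d)}.$$
Consequently, a bound of the form $N_\k(d,r)\le(2r)^{\exp((\log 2d)^{C})}$ holds for all totally imaginary number fields, with some absolute constant $C$,
if and only if a bound of this form holds for all $p$-adic fields.}

\medskip

We do not prove such a local bound here, and inserting Wooley's local bound into Theorem B gives nothing new. So the unconditional improvement
is the one in Theorem A, which is itself still far from Artin's conjecture. Over a fixed number field no bound polynomial in $d$ is possible, because of the
$p$-adic examples of Arkhipov and Karatsuba \cite{AK}.

Both theorems follow from a statement about arbitrary fields of characteristic zero. We say that forms $g_1,\ldots,g_s$ on a $\k$-vector space $W$ are
{\it $m$-free} if the tuples $(g_1\circ\phi,\ldots,g_s\circ\phi)$, for $\phi\in\Hom(\k^m,W)$, are Zariski dense among all tuples of forms of the same degrees in $m$ variables.

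\medskip

\noindent
{\bf Theorem C}. {\it Let $\k$ be a field of characteristic zero, let $d\ge2$ and $r,m\ge 1$, and set $R=(2rm)^{d^2}$.
For any forms $f_1,\ldots,f_r$ of positive degrees $\le d$ on a finite-dimensional $\k$-vector space $V$, one of the following holds.

\noindent
(i) There are at most $R$ forms of positive degrees $\le d/2$ on $V$ such that each of their common zeros in $V$ is a common zero of $f_1,\ldots,f_r$.

\noindent
(ii) There are a subspace $W\sub V$ and $m$-free forms $g_1,\ldots,g_s$ on $W$, with $1\le s\le r$ and $d/2<\deg g_j\le d$, such that
every $f_i|_W$ is a linear combination of the $g_j$.}

\medskip

So an arbitrary system of degree $d$ reduces either to a {\it general} system of degree at most $d$, to which the circle method applies, or to an arbitrary system of half the degree.
The recursion therefore has $\log_2 d$ steps rather than $d$.

The reason to expect a halving comes from the Schmidt rank \cite{Schmidt}: in a decomposition $f=\sum g_ih_i$, each product has a factor of degree $\le d/2$.
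The plan of passing to a linear subspace on which the equations of lower degree vanish, and then applying the circle method to the rest, is used in \cite{LSZ}.
The idea of differentiating the equations of a variety of restricted tensors is due to Draisma \cite{Draisma}, and was applied to forms by Bik, Draisma and Eggermont \cite{BDE}.
Our contribution is to replace regularization by a single chain of vectors, along which the Taylor coefficients of order $\le d/2$ vanish.
Its length is controlled by the dimension of the variety of restrictions. No notion of rank, and no smoothness of the auxiliary equations, is needed.

\section{Halving the degree}

Throughout this section $\k$ is a field of characteristic zero. We fix $d\ge2$, $m\ge1$ and a system of $r$ forms on $V$ as in Theorem C, and we set
$$\delta:=\lfloor d/2\rfloor,\qquad\text{so that}\qquad 2(\delta+1)>d.$$
For $1\le e\le d$, we collect the $r_e$ forms of degree $e$ into a map $F_e:V\to\k^{r_e}$. Elements of vector spaces are always $\k$-points.

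\subsection{The link of a subspace}

Consider the Taylor expansion
$$F_e(u+ty)=\sum_{j=0}^e t^jF_e^{(j)}(u;y).$$
Here $F_e^{(j)}$ has degree $e-j$ in $u$ and degree $j$ in $y$, and $F_e^{(e)}(u;y)=F_e(y)$. We set $F_e^{(j)}=0$ for $j>e$.

\begin{definition}
The {\it link} of a subspace $U\sub V$ is the cone
$$U^\sharp:=\{y\in V\ |\ F_e^{(j)}(u;y)=0 \text{ for all } u\in U,\ 1\le e\le d,\ 1\le j\le\delta\}.$$
We denote by $A_e(U)\sub\k^{r_e}$ the linear span of $F_e(U^\sharp)$, and we set $a(U):=\sum_e\dim A_e(U)$.
\end{definition}

Clearly $0\le a(U)\le r$. If $U\sub U'$ then $(U')^\sharp\sub U^\sharp$, and so $A_e(U')\sub A_e(U)$.

\begin{lemma}\label{link-lem}
(i) The link $U^\sharp$ is the set of common zeros of at most $r(\dim U+1)^{d-1}$ forms of positive degrees $\le\delta$.

\noindent
(ii) One has $A_e(U)=0$ for $e\le\delta$.

\noindent
(iii) If $W$ is a linear subspace contained in $U^\sharp$ and $y\in(U+W)^\sharp$, then $W+\k y\sub U^\sharp$.
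\end{lemma}

\begin{proof}
(i) Choose coordinates on $U$. Each of the $r$ given forms contributes at most one equation on $y$ for each monomial of degree $\le d-1$ in these coordinates.
There are at most $(\dim U+1)^{d-1}$ such monomials.

\noindent
(ii) Take $j=e$ in the definition of the link.

\noindent
(iii) Let $u\in U$, $w\in W$ and $c\in\k$. For $1\le j\le\delta$ the polynomial $F_e^{(j)}(u+tw;cy)$ in $t$ vanishes identically, because $u+tw\in U+W$ for all $t\in\k$.
Hence,
$$F_e(u+t(w+cy))\equiv F_e(u+tw)\equiv F_e(u) \pmod{t^{\delta+1}},$$
where the second congruence holds since $w\in U^\sharp$. Thus $w+cy\in U^\sharp$.
\end{proof}

\subsection{The variety of restrictions}

Let $S^e$ denote the space of forms of degree $e$ on $\k^m$. For a subspace $U\sub V$ we set
$$P(U):=\bigoplus_{\delta<e\le d}A_e(U)\ot S^e,$$
and we view it as an affine space over $\k$. Note that $\dim P(U)\le rm^d$.

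Let $W$ be a linear subspace contained in $U^\sharp$. For $\phi\in\Hom(\k^m,W)$ the tuple $F\circ\phi:=(F_e\circ\phi)_e$ belongs to $P(U)$, by Lemma \ref{link-lem}(ii).
We denote by $Z(W)\sub P(U)$ the Zariski closure of the set of all these tuples. Since $\k$ is infinite, $Z(W)$ is the closure of the image of an affine space under a morphism.
In particular, it is geometrically irreducible.

Here is the main step.

\begin{prop}\label{growth-prop}
Let $W$ be a linear subspace contained in $U^\sharp$. Assume that $a(U+W)=a(U)$ and $Z(W)\ne P(U)$.
Then there exists $y\in(U+W)^\sharp$ such that
$$\dim Z(W+\k y)>\dim Z(W).$$
\end{prop}

\begin{proof}
By Lemma \ref{link-lem}(iii), for every $y\in(U+W)^\sharp$ the variety $Z(W+\k y)\sub P(U)$ is defined. It is irreducible and contains $Z:=Z(W)$.
So if the assertion fails, then $Z(W+\k y)=Z$ for all such $y$. We assume this and show that $Z=P(U)$.

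The smooth locus of $Z$ is open and dense, so we can choose $\phi\in\Hom(\k^m,W)$ such that $\gamma:=F\circ\phi$ is a smooth point of $Z$.
Let $T\sub P(U)$ be the tangent space to $Z$ at $\gamma$.

\medskip

\noindent
{\bf Step 1}. Take $y\in(U+W)^\sharp$ and a linear form $\ell$ on $\k^m$, and set
$$\phi_t(x):=\phi(x)+t\,\ell(x)\,y\qquad (t\in\k).$$
Then $F\circ\phi_t\in Z$ for all $t$. Since $\phi(x)\in W$, the terms of orders $1,\ldots,\delta$ in $t$ vanish, and we get
$$F\circ\phi_t=\gamma+\sum_{j=\delta+1}^{d}t^j\gamma_j,$$
where $\gamma_j\in P(U)$ and the component of degree $e$ of $\gamma_j$ is
\begin{equation}\label{gamma-eq}
x\mapsto \ell(x)^j\,F_e^{(j)}(\phi(x);y).
\end{equation}

We claim that all the $\gamma_j$ lie in $T$. Indeed, for any polynomial $H$ vanishing on $Z$ we have the identity in $\k[t]$
$$0=H(F\circ\phi_t)\equiv\sum_{j=\delta+1}^d t^j\,dH_\gamma(\gamma_j)\pmod{t^{2(\delta+1)}}.$$
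Since $2(\delta+1)>d$, this gives $dH_\gamma(\gamma_j)=0$ for every $j$.

\medskip

\noindent
{\bf Step 2}. Let us prove by descending induction on $j$, for $d\ge j>\delta$, that $T$ contains $A_j(U)\ot S^j$.
Assume that $T$ contains $A_e(U)\ot S^e$ for all $e>j$. By \eqref{gamma-eq}, the components of $\gamma_j$ of degree $e<j$ are zero,
and its component of degree $j$ is $F_j(y)\ot\ell^j$. Hence, by Step 1,
$$F_j(y)\ot\ell^j\in T$$
for all $y\in(U+W)^\sharp$ and all $\ell$. The powers $\ell^j$ span $S^j$, since the characteristic is zero. The vectors $F_j(y)$ span $A_j(U+W)$,
which equals $A_j(U)$ because $a(U+W)=a(U)$. This proves the induction step.

\medskip

Thus $T=P(U)$. As $\gamma$ is a smooth point, $\dim Z=\dim P(U)$, and so $Z=P(U)$. This contradicts our assumption.
\end{proof}

\subsection{Proof of Theorem C}

We construct pairs of subspaces $(U,W)$ with $W\sub U^\sharp$, starting from $(0,0)$. As long as $Z(W)\neq P(U)$, we make one of the following two moves.
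\begin{itemize}
\item If $a(U+W)<a(U)$, we replace $(U,W)$ by $(U+W,0)$.
\item If $a(U+W)=a(U)$, we replace $W$ by $W+\k y$, with $y$ as in Proposition \ref{growth-prop}. This preserves the inclusion $W\sub U^\sharp$, by Lemma \ref{link-lem}(iii).
\end{itemize}
The first move lowers $a(U)$, so it occurs at most $r$ times. The second move keeps $U$ and raises $\dim Z(W)\le rm^d$, so it occurs at most $rm^d$ times in a row.
Only the second move enlarges $U+W$, and it does so by one dimension at most. Hence, the process stops at a pair with
$$Z(W)=P(U),\qquad \dim U\le (r+1)rm^d\le 2r^2m^d.$$

Suppose first that $a(U)=0$. Then all the given forms vanish on $U^\sharp$. By Lemma \ref{link-lem}(i), the link is cut out by at most
$$r(3r^2m^d)^{d-1}\le(2rm)^{d^2}=R$$
forms of degree $\le\delta$, so (i) holds.

Suppose now that $s:=a(U)>0$. Choose a basis in each $A_e(U)$, and let $g_1,\ldots,g_s$ be the coordinates of the maps $F_e|_W:W\to A_e(U)$ in these bases.
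They have degrees $>\delta$, hence $>d/2$, and each $f_i|_W$ is a linear combination of them. The equality $Z(W)=P(U)$ says exactly that they are $m$-free. So (ii) holds.
\qed

\subsection{Reduction to general systems}

\begin{definition}
We say that $\k$ has {\it property $G(d,r,m)$} if for every $1\le s\le r$ and all degrees $d_1,\ldots,d_s\in[2,d]$, there is a nonempty Zariski open subset of
$S^{d_1}\times\ldots\times S^{d_s}$ each of whose $\k$-points is a system with a nontrivial zero in $\k^m$.
\end{definition}

\begin{prop}\label{recursion-prop}
If $\k$ has property $G(d,r,m)$, where $d\ge2$, then
$$N_\k(d,r)\le N_\k\bigl(\lfloor d/2\rfloor,(2rm)^{d^2}\bigr).$$
\end{prop}

\begin{proof}
We apply Theorem C to a system on a space $V$ whose dimension equals the right-hand side, which we may assume to be finite.
In case (i), the forms of degree $\le d/2$ have a nontrivial common zero, and we are done.

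In case (ii), the forms $g_j$ have degrees $\ge2$. By $m$-freeness, we can choose $\phi\in\Hom(\k^m,W)$ such that the system $(g_j\circ\phi)$ lies in the open set given by $G(d,r,m)$,
and such that the gradient of $g_1\circ\phi$ vanishes only at the origin. The latter condition forces $\phi$ to be injective, since the gradient vanishes on $\ker\phi$.
If $x\ne0$ is a common zero of the $g_j\circ\phi$, then $\phi(x)\ne0$ is a common zero of the $f_i$.
\end{proof}

\begin{prop}\label{iteration-prop}
Let $a\ge1$ and $d_0\ge 1$ be integers. Assume that $\k$ has property $G(d,r,(2r)^{3ad})$ for all $2\le d\le d_0$ and all $r\ge1$. Then for $d\le d_0$ and all $r\ge 1$,
$$N_\k(d,r)\le(2r)^{a^{\log_2d}E(d)}.$$
\end{prop}

\begin{proof}
We use induction on $d$. For $d=1$ we have $N_\k(1,r)=r+1\le2r$ and $E(1)=1$.
For $d\ge2$, set $m=(2r)^{3ad}$ and $R=(2rm)^{d^2}$. Then
$$2R\le(2r)^{1+d^2+3ad^3}\le(2r)^{4ad^3}.$$
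The function $x\mapsto a^{\log_2x}E(x)$ is increasing for real $x\ge1$. So Proposition \ref{recursion-prop} and the induction hypothesis give
$$N_\k(d,r)\le(2R)^{a^{\log_2(d/2)}E(d/2)}\le(2r)^{a^{\log_2d}\cdot4d^3E(d/2)}.$$
Finally, with $\lambda=\log_2d\ge1$ we have
$$\log_2\bigl(4d^3E(d/2)\bigr)=2+3\lambda+(\lambda-1)(2\lambda+1)=2\lambda^2+2\lambda+1\le2\lambda^2+3\lambda=\log_2E(d).\qedhere$$
\end{proof}

\section{Systems over number fields}

\subsection{The Hasse principle for general systems}

We use the following theorem of Frei and Madritsch \cite{FM}, which extends to number fields a theorem of Browning and Heath-Brown \cite{BHB}.
Consider a system of forms in $m$ variables over a number field $K$, with $r_e$ forms of degree $e$ for $1\le e\le d$.
Let $B_e$ be the dimension of the locus in $\A^m$ where the Jacobian matrix of the forms of degree $e$ has rank $<r_e$, with $B_e=0$ if $r_e=0$.
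Assume that $B_e<m$ for all $e$, and set
$$\DD_e:=\sum_{j\le e}jr_j,\qquad \sigma_e:=\sum_{j\ge e}\frac{2^{j-1}(j-1)r_j}{m-B_j}.$$

\begin{theorem}[\cite{FM}]\label{FM-thm}
Suppose that
\begin{equation}\label{FM-eq}
\DD_e\Bigl(\frac{2^{e-1}}{m-B_e}+\sigma_{e+1}\Bigr)+\sigma_{e+1}+\sum_{j>e}\sigma_jr_j<1
\end{equation}
for $e=0$ and for every $e$ with $r_e>0$. If the system has a nonsingular zero over every completion of $K$, then it has a nontrivial zero over $K$.
\end{theorem}

(The result of \cite{FM} is an asymptotic formula for the number of zeros, whose leading constant is positive under this local assumption.)

We call a system of $s$ forms {\it nonsingular} if its Jacobian matrix has rank $s$ at every nonzero common zero over the algebraic closure.
We call it {\it good} if it is nonsingular and, for each $e$, the subsystem of forms of degree $e$ is nonsingular as well.
By Bertini's theorem, good systems of given degrees form a nonempty Zariski open set.

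\begin{lemma}\label{good-lem}
Let $d\ge2$ and $m\ge(2r)^{3d}$. If a good system of at most $r$ forms of degrees $\le d$ in $m$ variables over a number field $K$ has a nontrivial zero over every completion of $K$,
then it has a nontrivial zero over $K$.
\end{lemma}

\begin{proof}
The local zeros are automatically nonsingular, so it is enough to check \eqref{FM-eq}.
For $r_e>0$, the locus defining $B_e$ is a cone that meets the zero set of the $r_e$ forms of degree $e$ only at the origin. Hence, $B_e\le r_e\le r$.
Set $b=m-r$. Then $\DD_e\le dr$ and $\sigma_e\le2^{d-1}(d-1)r/b$, so the left-hand side of \eqref{FM-eq} is at most
$$\frac{2^{d-1}}{b}\bigl((d^2-1)r^2+(2d-1)r\bigr)<\frac{2^dd^2r^2}{b}.$$
Since $m\ge8^dr^2\ge2^{d+1}d^2r^2$, we have $b\ge2^dd^2r^2$, and the assertion follows.
\end{proof}

\subsection{Proof of Theorem A}

We will use a theorem of Lang \cite{Lang}: over the maximal unramified extension of a $p$-adic field, forms of degrees $d_1,\ldots,d_s$ in more than $d_1+\ldots+d_s$ variables
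have a nontrivial common zero.

\medskip

\noindent
{\bf Step 1}. We claim that $\k$ has property $G(d,r,m)$ for $m=(2r)^{3d}$, $d\ge2$.
Take a good system of at most $r$ forms of degrees $\le d$ in $m$ variables over $\k$. It is defined over a number field $K_0\sub\k$, and we can assume that $\sqrt{-1}\in K_0$.
It cuts out a smooth complete intersection $X\sub\P^{m-1}$ of positive dimension, so $X$ is geometrically irreducible.
By the Lang--Weil estimate and Hensel's lemma, $X$ has a point over $K_{0,v}$ for all $v$ outside a finite set $\Sigma$ of finite places.

Since $m>rd$, Lang's theorem shows that for each $v\in\Sigma$ the variety $X$ has a point over a finite unramified extension of $K_{0,v}$.
Such an extension is generated by a root of unity. Hence, there is an integer $n_0$ such that $X$ has a point over $K_{0,v}(\mu_{n_0})$ for all $v\in\Sigma$.
Thus $X$ has points over all completions of the number field $K=K_0(\mu_{n_0})$, which is contained in $\k$. By Lemma \ref{good-lem}, $X(K)\ne\emptyset$. This proves the claim.

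\medskip

\noindent
{\bf Step 2}. Proposition \ref{iteration-prop} with $a=1$ now gives $N_\k(d,r)\le(2r)^{E(d)}$.

\medskip

\noindent
{\bf Step 3}. Let $f$ be a form of degree $d\ge2$ on $\k^n$, and set $u_0=\lfloor\frac12n^{1/(dE(d))}\rfloor$.
It is enough to show that a subspace $U$ of dimension $u<u_0$ on which $f$ vanishes can be enlarged.
The condition that $f$ vanishes on $U+\k y$ is given by at most $(u+1)^{d-1}$ forms in $y$ of positive degrees $\le d$, by the count in Lemma \ref{link-lem}(i).
We add $u$ linear forms that cut out a complement to $U$. In total there are at most $(u+1)^d$ forms, and
$$\bigl(2(u+1)^d\bigr)^{E(d)}\le(2u_0)^{dE(d)}\le n.$$
By Step 2 they have a common zero $y\neq0$. Then $y\notin U$ and $f$ vanishes on $U+\k y$.
\qed

\subsection{Proof of Theorem B}

Let $2\le e\le d$ and $m=(2r)^{3ae}$. Consider a good system of at most $r$ forms of degrees $\le e$ in $m$ variables over $\k$.
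It has a nontrivial zero at each finite place, because $N_{\k_v}(e,r)\le N_{\k_v}(d,r)\le(2r)^a\le m$.
It also has one at each infinite place, because these places are complex and $m>r$.
By Lemma \ref{good-lem} it has a nontrivial zero over $\k$. Thus $\k$ has property $G(e,r,(2r)^{3ae})$ for all $2\le e\le d$ and all $r$,
and Proposition \ref{iteration-prop} gives the required inequality.

If $\log a$ is bounded by a fixed power of $\log 2d$, then so is the logarithm of $a^{\log_2d}E(d)$. This proves one direction of the last assertion.

For the converse, let $L$ be a finite extension of $\Q_p$. By Krasner's lemma, $L$ is a completion of a number field.
After adjoining the square root of a negative integer that is a square in $\Q_p$, we get a totally imaginary number field $\k$ with completion $L$.
Any system over $L$ in $n=N_\k(d,r)$ variables is a limit of systems over $\k$, each of which has a zero in $\P^{n-1}(\k)$.
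Since $\P^{n-1}(L)$ is compact, the limit system has a zero too. Hence, $N_L(d,r)\le N_\k(d,r)$.
\qed

\begin{remark}
Theorem A also bounds the Zariski closure of the set of rational zeros. Every $\k$-linear subspace of dimension $\lceil(2r)^{E(d)}\rceil$ contains a nontrivial zero,
whereas a cone of codimension $c$ meets a general subspace of dimension $c$ only at the origin.
So for $\k$ as in Theorem A, and for $r$ forms of degree $\le d$ in any number $n$ of variables, the closure of the set of zeros in $\k^n$ has codimension less than $(2r)^{E(d)}$.
For these fields this makes the exponent in the density theorem of \cite{LSZ} explicit and quasi-polynomial in $d$.
\end{remark}

\end{document}
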